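\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\cc}{\mathfrak c}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}
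\title[Integral higher Chow cycles]{Integral higher Chow cycles on products of elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beilinson's conjecture predicts the rank of the integral part of $K_1$ of a product of two elliptic curves. We prove that the rank is at least as large as predicted for geometrically non-isogenous curves over a totally real field which are parametrized by a common Shimura curve. The cycles are integral at every prime, including all primes of bad reduction.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

By Dirichlet's theorem, the rank of the unit group of a number field is the order of vanishing of its zeta function at $s=0$. Extending work of Bloch, Beilinson \cite{Be} conjectured a similar statement for every smooth projective variety $X$ over a number field $L$. We are concerned with $L(H^2(X),s)$ at $s=1$, where the multiplicative group is replaced by $H^3_{\mathcal M}(X,\Q(2))$. If $X$ is a surface, then elements of this group are represented by \emph{closed chains}. These are finite sums $\cc=\sum_j(C_j,f_j)$ of curves $C_j\to X$ and rational functions $f_j$ on them, with $\sum_j\dv(f_j)=0$ on $X$. Up to a constant, the regulator of $\cc$ is the functional
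\[
\langle\cc,\alpha\rangle:=\sum_{\sigma:L\to\C}\sum_j\int_{C_{j,\sigma}}\log|f_j|^2\,\alpha_\sigma
\]
on families $\alpha=(\alpha_\sigma)$ of closed $(1,1)$-forms.

The analogue of the unit group is the subspace $H^3_{\mathcal M}(X,\Q(2))_\Z$ of \emph{integral} classes, namely those which extend to a regular proper model. Scholl \cite{Sc1} gave a definition which does not presuppose such a model. Beilinson conjectured that the regulator and the cycle class map induce an isomorphism
\begin{equation}\label{eq:reg}
\left(H^3_{\mathcal M}(X,\Q(2))_\Z\oplus \mathrm{NS}(X)_\Q\right)\otimes\R\longrightarrow H^3_{\mathcal D}(X_{/\R},\R(2)).
\end{equation}
Surjectivity is the half of this conjecture which asserts that cycles exist.

For products of modular curves, and hence of elliptic curves over $\Q$, Beilinson built the required chains from modular units. Their integrality was settled by Scholl \cite{Sc1,Sc2}, and higher weights were treated by Brunault and Chida \cite{BC}. Over $\C$, where integrality plays no role, Chen and Lewis \cite{CL} proved surjectivity for general abelian surfaces. Over a totally real field $F\neq\Q$, Beilinson's construction breaks down, because Shimura curves have no cusps. At the same time one needs $[F:\Q]$ independent indecomposable classes instead of one. Borcherds products on special subvarieties have been studied as a substitute for modular units by Garcia \cite{Ga}, who related the resulting currents to theta lifts from $\Sp_4$, and by Ma \cite{Ma}. It remains to make such chains closed and integral without losing their regulators. We show that this is possible.

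\begin{theorem}\label{thm:ell}
Let $E_1,E_2$ be elliptic curves over a totally real field $F$ which are not isogenous over $\overline F$. Assume one of the following:
\begin{enumerate}[label={\rm(\alph*)}]
\item the degree $[F:\Q]$ is odd and both curves are modular;
\item there is a prime of $F$ at which neither $j(E_1)$ nor $j(E_2)$ is integral.
\end{enumerate}
Let $L$ be $F$ or a finite compositum of quadratic extensions of $F$. Then \eqref{eq:reg} is surjective for $X=E_1\times E_2$ over $L$. In particular, if $L$ has signature $(r_1,r_2)$, then
\[
\dim_\Q H^3_{\mathcal M}(X,\Q(2))_\Z\geq 3r_1+4r_2-2.
\]
\end{theorem}

\begin{corollary}\label{cor:Q}
Let $E_1,E_2$ be elliptic curves over $\Q$, not isogenous over $\overline\Q$, and suppose that the denominators of their $j$-invariants have a common prime factor. Then \eqref{eq:reg} is surjective for $E_1\times E_2$ over every totally real field and over every CM field.
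\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}[leftmargin=*]
\item The number $3r_1+4r_2-2$ is the order of vanishing of $L(H^2(X),s)$ at $s=1$. We prove neither the opposite inequality nor Beilinson's formula for the leading coefficient.
\item Condition (a) holds for all pairs of curves over totally real cubic fields, by \cite{DNS}.
\end{enumerate}
\end{remarks}

The method also applies to simple abelian varieties.

\begin{theorem}\label{thm:RM}
Let $A$ be an abelian variety over a totally real field $F$ such that $\mathrm{End}_F(A)_\Q$ is a totally real field of degree $\dim A$ and $\mathrm{End}_{\overline F}(A)$ is commutative. Assume that $[F:\Q]$ is odd and $A$ is modular, or that $A$ has potentially toric reduction at some prime. Then \eqref{eq:reg} is surjective for $A$.
\end{theorem}

Both theorems come from a statement about the Shimura curves $M_U$ over a totally real field $F\ne\Q$, which are recalled in Subsection \ref{sec:curves}. Let $\pi_1,\pi_2$ be cuspidal representations of $\PGL_2$ over $F$, of parallel weight two, which occur in the cohomology of these curves. For a real place $\sigma$, let $\mathcal A_\sigma(U)$ be spanned by the forms $\mathrm{pr}_1^*\eta_1\wedge\mathrm{pr}_2^*\overline{\eta_2}$ on $M_{U,\sigma}\times M_{U,\sigma}$. Here $(\eta_1,\eta_2)$ runs over pairs of holomorphic differentials belonging to $(\pi_1,\pi_2)$ or to $(\pi_2,\pi_1)$.

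\begin{theorem}\label{thm:main}
Suppose that $\pi_2$ is not a twist of $\pi_1$. If $\alpha\in\bigoplus_\sigma\mathcal A_\sigma(U)$ pairs to zero with $H^3_{\mathcal M}(M_U\times M_U,\Q(2))_\Z$, then $\alpha=0$.
\end{theorem}

Given such an $\alpha$, we obtain a linear form on zero-cycles. We show that its values on CM-cycles are the coefficients of a mock Hilbert--Siegel modular form, whose shadow is a theta lift of $\alpha$. This mock form has moderate growth, so Stokes' theorem forces the shadow to vanish. The primes of bad reduction contribute additional terms to its Fourier--Jacobi coefficients. The key to integrality is that, for suitable Schwartz functions, these terms are theta series whose level does not depend on the index.

Several ingredients are due to others. The study of special cycles through their Fourier--Jacobi coefficients goes back to Zhang \cite{Zh}, and it was extended to Green currents by Sankaran \cite{Sa}. Automatic convergence of the resulting series was proven by Bruinier and Raum \cite{BR} over $\Q$, and by Raum \cite{Rau} for unitary groups over CM fields. Our version follows the method of Pollack \cite{Po}. The use of degenerate Schwartz functions at bad primes is taken from Yuan, Zhang, and Zhang \cite{YZZ2}. A relation between Beilinson's conjecture and non-holomorphic Siegel modular forms of weight two was described by Horawa and Prasanna \cite{HP}.

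Section \ref{sec:prelim} collects facts about Shimura curves and their CM-cycles. In Section \ref{sec:pot} we attach local potentials to $\alpha$, and in Section \ref{sec:conv} we prove that the generating series converges. Section \ref{sec:theta} deals with the theta lift. The results above are proven in Section \ref{sec:proofs}, and Section \ref{sec:future} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Shimura curves and their models}\label{sec:curves}
Let $F$ be totally real of degree $d>1$, with ring of integers $\OO$ and finite adeles $\A_f$. Let $\B$ be a quaternion algebra over $\A_f$ whose number of ramified places is congruent to $d+1$ modulo $2$. We write $Q$ for the reduced norm, use a superscript $0$ for elements of trace zero, and set $G:=\B^\times/\A_f^\times$. For each real place $\sigma$ there is a quaternion algebra $B_\sigma$ over $F$ with finite part $\B$ which is split at $\sigma$ and at no other real place. The Shimura curves $M_U$, for $U\subset G$ compact open, are smooth and projective over $F$. The group $G$ acts on the right of $M:=\varprojlim M_U$, and for every $\sigma$ we have
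\[
M_{U,\sigma}(\C)=B_\sigma^\times\backslash(\C\setminus\R)\times G/U
\]
(see Section 3.1 of \cite{YZZ2}; we have divided by the center).

We always take $U=\prod_vU_v$ together with a finite set $S$ of finite places which contains those ramified in $\B$. We assume that $U_v=\PGL_2(\OO_v)$ for $v\notin S$, and that $U_v$ is torsion-free for at least two $v\in S$. Set $X:=M_U\times M_U$. For $\xi\in\B^\times$ let $U_\xi:=U\cap\xi U\xi^{-1}$, and define the \emph{Hecke curve}
\[
\iota_\xi:C_\xi:=M_{U_\xi}\longrightarrow X,\qquad P\longmapsto(P,P\xi).
\]
We require the following facts from \cite{Ca} and \cite{BZ}; see also Sections 8.2 and 8.3 of \cite{YZZ2}.
\begin{enumerate}[leftmargin=*,label={(M\arabic*)}]
\item For $v\notin S$, the curve $M_U$ has a smooth proper model over $\OO_v$. By the congruence relation, every component of the reduction of $\iota_\xi(C_\xi)$ is a component of a prime-to-$v$ Hecke correspondence composed with a power of Frobenius or of its transpose.
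\item For $v\in S$, choose a finite Galois extension $L_v/F_v$ over which the minimal regular model $\mathcal M$ of $M_U$ is semistable with smooth components. For open $W\subset U^v$, the cover $M_{U_vW}\to M_U$ extends to a finite \'etale cover of $\mathcal M$. Indeed, on the models of Carayol and Drinfeld the stabilizer of a point in $U^v$ is a finite group of rational elements, and thus trivial by our assumption on $U$. Purity of the branch locus then gives the claim for $\mathcal M$.
\item For $v\in S$, let $B'$ be the totally definite quaternion algebra over $F$ which agrees with $\B$ away from $v$, and let $G':=B'^\times/F^\times$. There is a tower $\mathcal H$ of smooth rigid curves over $\C_v$ (the Lubin--Tate or Drinfeld tower, modulo the center), with a right action of $G_v$ and a commuting continuous left action of $G'(F_v)$. It comes with an equivariant open embedding
\[
G'(F)\backslash\mathcal H\times G^v\longrightarrow M(\C_v).
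\]
If a quadratic field extension $K_0/F_v$ is embedded in both $B'_v$ and $\B_v$, then some $u_0\in\mathcal H$ satisfies $tu_0=u_0t$ for all $t\in K_0^\times$.
\end{enumerate}

\subsection{Integrality}
From now on, cycles and chains have complex coefficients. For $v\in S$ let $\mathcal X$ be the blow-up of $\mathcal M\times\mathcal M$ at its singular points. These are ordinary double points, so $\mathcal X$ is regular, and the components of its special fiber $\mathcal X_s$ are smooth. By (M2), prime-to-$v$ Hecke correspondences extend to finite \'etale correspondences on $\mathcal X$. For $v\notin S$ let $\mathcal X$ be the square of the smooth model.

Let $\partial_v(C,f)\in N_v:=\mathrm{CH}_1(\mathcal X_s)\otimes\C$ be the class of the vertical part of the divisor of $f$. By Section 2 of \cite{Sc2}, a closed chain $\cc$ is integral if and only if $\partial_v\cc=0$ for all $v$. Integral classes are preserved by algebraic correspondences \cite{Sc1}.

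\subsection{CM-cycles and Jacobi forms}
The special orthogonal group $H_f$ of $(\B,Q)$ consists of the maps $x\mapsto b_1xb_2^{-1}$ with $Q(b_1)=Q(b_2)$. Fix Haar measures on $G$ and $H_f$. For $x=(x_1,x_2)$, let $Q(x)$ be the Gram matrix, with diagonal entries $Q(x_j)$. We call a Schwartz function $\varphi$ on $\B^2$ \emph{admissible} if it is invariant under $H_f\cap(U\times U)$ and the binary form $Q(x_v)$ is anisotropic for all $v\in S$ and all $x$ in its support.

We write symmetric matrices over $F$ with non-zero upper left entry as
\begin{equation}\label{eq:T}
T=m\begin{pmatrix}1&r\\r&r^2+\Delta\end{pmatrix},
\end{equation}
and we set $T[\delta]:=\delta^tT\delta$. The notation $T\gg0$ means that $T$ is totally positive definite, and $\|\cdot\|$ is a norm taken over all real places.

If $x\in\B^2$ and $Q(x)=T\gg0$, then $x=(\xi,(r+y)\xi)$ with $Q(\xi)=m$, $y\in\B^0$, and $Q(y)=\Delta$. The algebra $K:=F+Fy$ is a CM field. The points of $M$ fixed by $K^\times$ form two orbits under $(K\otimes\A_f)^\times$. They are distinguished by the action of $K^\times$ on the tangent line, so that they are interchanged by every Galois automorphism over $F$ which is non-trivial on $K$. Let $\mu_y$ be the invariant probability measure on these points which gives both orbits the same mass. Then
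\[
z(x):=\iota_{\xi*}\mu_y
\]
is an $F$-rational zero-cycle on $X$. It only depends on the $F$-span $K\xi$ of $x_1$ and $x_2$. The group $K^1:=K^\times/F^\times$ embeds in the stabilizer of $x$ through $t\mapsto(t,\xi^{-1}t\xi)$, and we define
\[
Z(T,\varphi):=\int_{K^1\backslash H_f}\varphi(h^{-1}x)z(h^{-1}x)\,dh.
\]
This is independent of $x$ by Witt's theorem, and it is taken to be zero if no $x$ exists. For $\delta\in\GL_2(F)$, the function $\varphi_\delta(x):=\varphi(x\delta^{-1})$ is again admissible, and
\begin{equation}\label{eq:sym}
Z(T[\delta],\varphi_\delta)=Z(T,\varphi).
\end{equation}

Similarly, a $U_\xi$-invariant Schwartz function $\phi$ on $\B^0$ gives the Heegner divisor
\[
Z(\Delta,\phi):=\int_{K^1\backslash G}\phi(g^{-1}yg)\mu_{g^{-1}yg}\,dg
\]
on $C_\xi$. The stabilizer of $\xi$ in $H_f$ is isomorphic to $G$. With $\varphi_{\xi,r}(y):=\varphi(\xi,(r+y)\xi)$, integration in stages therefore yields
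\begin{equation}\label{eq:fubini}
Z(T,\varphi)=\sum_{\xi}\vol(\xi)\,\iota_{\xi*}Z(\Delta,\varphi_{\xi,r}).
\end{equation}
Here $\xi$ runs over representatives of the orbits of $H_f\cap(U\times U)$ on vectors of norm $m$, and $\vol(\xi)$ is the quotient measure of the orbit. Only finitely many $\xi$ contribute.

Let $\mathcal Z=\left(\begin{smallmatrix}\tau'&z\\z&\tau\end{smallmatrix}\right)$ lie in the $d$-th power of the Siegel upper half-space, and set $q^T:=e^{2\pi i\Tr\operatorname{tr}(T\mathcal Z)}$. We embed $\SL_2$ in $\Sp_4$ as the group which acts on $\tau$, and write $\Gamma(\nn)\subset\SL_2(\OO)$ for the principal congruence subgroup. \emph{Invariance} always refers to the slash operator of parallel weight two. For $\xi$ of norm $m\gg0$ and a linear form $\ell$ on the divisors of $C_\xi$, let
\[
J_\xi(\ell):=\sum_{T\gg0,\ T_{11}=m}\ell\big(Z(\Delta,\varphi_{\xi,r})\big)q^T.
\]

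\begin{lemma}\label{lem:GKZ}
For admissible $\varphi$ there is an ideal $\nn$, independent of $m$ and $\xi$, such that $J_\xi(\ell)$ converges and is $\Gamma(\nn)$-invariant whenever $\ell$ vanishes on principal divisors.
\end{lemma}
\begin{proof}
We use the Gross--Kohnen--Zagier theorem over $F$ (Theorem 1.3 of \cite{YZZ1}). It states that $\sum_\Delta\ell(Z(\Delta,\phi))e^{2\pi i\Tr(m\Delta\tau)}$, completed by a constant multiple of $\phi(0)$, is a holomorphic form of weight $3/2$ which transforms through the Weil representation of $(\B^0,mQ)$ acting on $\phi$. Admissibility gives $\varphi_{\xi,r}(0)=0$. After multiplying by the Jacobi theta series in the variable $r$, we see that $J_\xi(\ell)$ is invariant under each element of $\SL_2(F)$ which fixes $\varphi(\xi,\cdot)$ in the Weil representation. These functions lie in a fixed finite-dimensional space.
\end{proof}

\section{Local potentials}\label{sec:pot}

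In this section and the next, $\alpha$ satisfies the hypothesis of Theorem \ref{thm:main} and $\varphi$ is admissible. Implied constants may depend on these data, but not on $m$, $\xi$, or $T$.

\subsection{Construction of the potentials}

\begin{lemma}\label{lem:kv}
There are linear forms $k_v$ on $N_v$, for $v\in S$, such that
\[
\langle\cc,\alpha\rangle+\sum_{v\in S}k_v(\partial_v\cc)=0
\]
for every closed chain $\cc$ on Hecke curves. Moreover, $k_v$ vanishes on the specialization of each connected component of a Hecke curve over $L_v$.
\end{lemma}
\begin{proof}
Choose an element $e$ of the Hecke algebra of $X$ away from $S$ which acts on cohomology as the projector onto the $(\pi_1,\pi_2)$- and $(\pi_2,\pi_1)$-parts. The characteristic function of a geometric component of $M$ is a combination of characters of the reduced norm. Hence a geometric component of a Hecke curve, viewed as a correspondence, maps the $\pi_1$-part of the cohomology to the parts belonging to twists of $\pi_1$, and likewise for $\pi_2$. Its cohomology class is thus annihilated by $e$. Since $e$ also annihilates $\mathrm{Pic}^0(X)$, its divisor class is annihilated once we replace $e$ by $e^2$.

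By (M1), the same argument applies to the components of the reductions at $v\notin S$. Thus $\partial_v(e\cc)=e\partial_v\cc=0$ for these $v$. If $e\partial_v\cc=0$ holds for $v\in S$ as well, then $e\cc$ is integral, and so $\langle\cc,\alpha\rangle=\langle e\cc,\alpha\rangle=0$. Therefore $\cc\mapsto\langle\cc,\alpha\rangle$ factors through $(e\partial_v\cc)_{v\in S}$, which gives both claims.
\end{proof}

We extend functions on a curve additively to divisors.

\begin{lemma}\label{lem:pot}
There are functions $h_{\xi,\sigma}$ on $C_{\xi,\sigma}(\C)$, for each real place $\sigma$, and Galois invariant functions $h_{\xi,v}$ on $C_\xi(\C_v)$, for $v\in S$, such that for $f\in F(C_\xi)^\times$ we have
\[
h_{\xi,\sigma}(\dv f)=\int_{C_{\xi,\sigma}}\log|f|^2\alpha_\sigma,\qquad h_{\xi,v}(\dv f)=k_v\big(\partial_v(C_\xi,f)\big).
\]
If $Q(\xi)=m\gg0$ and $\varphi(\xi,\cdot)\neq0$, then they are all $\ll\Nm(m)^{O(1)}$.
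\end{lemma}
\begin{proof}
For the $\xi$ in the last assertion, $\xi_v$ lies in a compact subset of $\B_v^\times$ for $v\in S$, by admissibility. Hence the degree $N:=[U:U_\xi]$ is $\ll\Nm(m)^{O(1)}$.

By the proof of Lemma \ref{lem:kv}, the form $\iota_\xi^*\alpha_\sigma$ has integral zero on each component. We let $h_{\xi,\sigma}$ be the solution of $dd^ch=\iota_\xi^*\alpha_\sigma$ with mean zero on each component, where $dd^c\log|f|^2=\delta_{\dv f}$. The right-hand side is uniformly bounded in the hyperbolic metric. As $C_\xi$ is an unramified cover of $M_U$ of degree $N$, its first positive eigenvalue is $\gg N^{-2}$ by Cheeger's inequality. This bounds $h_{\xi,\sigma}$ in $L^2$, and then pointwise by local elliptic estimates.

Now let $v\in S$. Choose a regular proper model $\mathcal C_0$ of $M_{U_{\xi,v}U^v}$ over the integers of $L_v$, stable under $\mathrm{Gal}(L_v/F_v)$, on which $\iota_{\xi_v}$ extends to a morphism to $\mathcal X$. It only depends on $\xi_vU_v$, so finitely many models suffice for the last assertion. By (M2), the normalization $\mathcal C$ of $\mathcal C_0$ in $C_\xi$ is finite \'etale over $\mathcal C_0$. The map $\iota_\xi$ extends to $\mathcal C\to\mathcal X$, because $\xi^v$ acts by a finite \'etale correspondence.

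Let $\Gamma$ run over the components of the special fiber of $\mathcal C$, with multiplicities $m_\Gamma$, and put $w_\Gamma:=k_v(\iota_{\xi*}\Gamma)$. By Lemma \ref{lem:kv}, we have $\sum m_\Gamma w_\Gamma=0$ on every connected component. Hence there is a vertical divisor $\mathcal V=\sum m_\Gamma u_\Gamma\Gamma$ with $\mathcal V\cdot\Gamma=-w_\Gamma$ for all $\Gamma$. Define
\begin{equation}\label{eq:model}
h_{\xi,v}(P):=\sum_\Gamma m_\Gamma u_\Gamma\ord_{L_v}\big(t_\Gamma(P)\big),
\end{equation}
where $t_\Gamma$ is a local equation of $\Gamma$ at the reduction of $P$. The required identity says that $\mathcal V$ has intersection number zero with the divisor of $f$ on $\mathcal C$. We may average over $\mathrm{Gal}(L_v/F_v)$.

On a smooth projective surface over a finite field, the class of an effective divisor in the finite-dimensional space $\mathrm{Pic}\otimes\R$ is bounded by a constant times its degree. Thus $\sum m_\Gamma|w_\Gamma|$ is bounded by a constant times the degree of $\iota_{\xi*}C_\xi$, which is $O(N)$. The $u_\Gamma$ solve a Laplace equation on the dual graph, which has $O(N)$ vertices and edge weights at least one. We may therefore choose them to be $O(N^2)$. Finally, \eqref{eq:model} is a convex combination of the $u_\Gamma$.
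\end{proof}

Let $w$ run over $S$ and the real places. By Lemmas \ref{lem:kv} and \ref{lem:pot}, the linear form $(C_\xi,f)\mapsto\sum_wh_{\xi,w}(\dv f)$ vanishes on closed chains. Hence there is a linear form $k$ on the $F$-rational zero-cycles of $X$ such that, for every $\xi$,
\[
\ell_\xi:=k\circ\iota_{\xi*}-\sum_wh_{\xi,w}
\]
vanishes on principal divisors. We set $c(T,\varphi):=k(Z(T,\varphi))$. By \eqref{eq:fubini}, we have
\begin{equation}\label{eq:FJ}
\sum_{T\gg0,\ T_{11}=m}c(T,\varphi)q^T=\sum_\xi\vol(\xi)\Big(J_\xi(\ell_\xi)+\sum_wJ_\xi(h_{\xi,w})\Big).
\end{equation}

\subsection{The finite places}

\begin{proposition}\label{prop:finite}
There is an ideal $\nn$, independent of $m$ and $\xi$, such that $J_\xi(h_{\xi,v})$ is $\Gamma(\nn)$-invariant for all $v\in S$.
\end{proposition}
\begin{proof}
By linearity, we may assume that $\varphi=\varphi_v\otimes\varphi^v$. Since $\xi_v$ stays in a compact subset of $\B_v^\times$, only finitely many functions $(r,y)\mapsto\varphi_v(\xi_v,(r+y)\xi_v)$ occur. Each is a linear combination of characteristic functions of sets $R\times\Omega$. Here $R\subset F_v$ is compact open, and $\Omega$ is the orbit of some $y_0\in\B_v^0$ under conjugation by $U_{\xi,v}$ and multiplication by a small open subgroup $\Lambda\subset\OO_v^\times$ with $-1\notin\Lambda$. It suffices to treat one such set.

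By admissibility, $K_0:=F_v[y_0]$ is a field. Embed it in $B_v'$, write $y_0'$ for the image of $y_0$, and choose $u_0$ as in (M3). We obtain a function on $G'(F)\backslash G'(\A_f)$ by setting
\[
f_\xi(b):=h_{\xi,v}\big([b_vu_0,b^v]\big).
\]
We claim that $f_\xi$ is right invariant under a compact open subgroup $J\subset G'(F_v)$ which is independent of $\xi$. The quotient $G'(F)\backslash G'(\A_f)$ is compact. So we only need to consider $b_v$ in a compact set and $b^v$ in finitely many cosets of $U^v$. By continuity, we can choose $J$ such that the image of $b_vJu_0$ in $\mathcal H/U_{\xi,v}$ always lies in a disc which maps into a single residue class of $\mathcal C_0$. A disc is connected, so it also maps into a single residue class of the \'etale cover $\mathcal C$. The $t_\Gamma$ in \eqref{eq:model} are then units on this disc, and hence have constant valuation. This proves the claim.

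Let $y\in\B^0$ have norm $\Delta\gg0$ and satisfy $y_v=\lambda y_0$ with $\lambda\in\Lambda$. By the Hasse--Minkowski and Skolem--Noether theorems, there are $y'\in B'^0$ and $b\in G'(\A_f)$ with $b^{-1}y'b=(\lambda y_0',y^v)$. The point $[b_vu_0,b^v]$ is fixed by $K^\times$, where $K=F[y]\cong F[y']$. Since $K_v$ is a field, the Galois group of $F_v$ interchanges the two orbits in the support of $\mu_y$. Thus $h_{\xi,v}$ has the same average on both. By weak approximation, $K^1(\A_f^v)$ has dense image in $K^1\backslash K^1(\A_f)$. We conclude that $h_{\xi,v}(\mu_y)$ is the average of $f_\xi(tb)$ over $t\in K^1\backslash K^1(\A_f)$.

Let $\Omega'$ be the orbit of $y_0'$ under $J$ and $\Lambda$. For a $U_\xi^v$-invariant Schwartz function $\phi^v$ away from $v$, integrating the last identity gives
\[
h_{\xi,v}\big(Z(\Delta,1_\Omega\otimes\phi^v)\big)=c_0\int_{G'(F)\backslash G'(\A_f)}f_\xi(b)\sum_{y'\in B'^0,\ Q(y')=\Delta}(1_{\Omega'}\otimes\phi^v)(b^{-1}y'b)\,db.
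\]
The constant $c_0$ is the ratio of the volumes of the images of $U_{\xi,v}$ in $K_0^\times\backslash G_v$ and of $J$ in $K_0^\times\backslash G'(F_v)$. In particular, it is independent of $\Delta$.

Hence $J_\xi(h_{\xi,v})$ is a finite combination of Jacobi theta series of the positive definite space $(B',mQ)$. Away from $v$, the Schwartz function is $\varphi^v(\xi^v,\cdot)$, transported by an isometry. At $v$ it is, up to an isometry, one of finitely many functions $1_{R\times\Omega'}$, and $m$ lies in a compact subset of $F_v^\times$. The level of these theta series is therefore bounded.
\end{proof}

\subsection{The infinite places}
Fix $\sigma$ and let $V:=(B_\sigma,Q)$ and $H:=\SO(V)$. The quotient $[H]:=H(F)\backslash H(\A)$ is compact, since $V$ is anisotropic. We identify $V\otimes_\sigma\R=M_2(\R)$ with $\C\oplus\C$ through coordinates $(p,n)$ such that $Q=|p|^2-|n|^2$, where $n=0$ on the subalgebra which fixes $i$.

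The form $\alpha_\sigma$ corresponds to an automorphic form $\Phi(g_1,g_2)$ on $(B_\sigma^\times/F^\times)^2$ of weight $(2,-2)$ at $\sigma$. We orient $p$ so that $\Phi(h)p(h_\sigma^{-1}x)^2$ is right invariant under $\SO(2)\times\SO(2)$. Up to a fixed constant, $\Phi(g,g\xi)$ is the density of $\iota_\xi^*\alpha_\sigma$ with respect to hyperbolic measure.

Let $\mathrm E(s):=\int_1^\infty e^{-st}\frac{dt}t$. For $T$ as in \eqref{eq:T} with $m\gg0$, and for $t>0$, define
\[
\beta_{\xi,\sigma}(T,t):=\int_{[B_\sigma^\times/F^\times]}\Phi(g,g\xi)\sum_{y\in B_\sigma^0,\ Q(y)=\Delta}\varphi_{\xi,r}(g_f^{-1}yg_f)\,\mathrm E\big(4\pi t\sigma(m)|n(g_\sigma^{-1}yg_\sigma)|^2\big)dg.
\]
Here $\sigma(\Delta)$ may be negative.

\begin{lemma}\label{lem:infinite}
There are a constant $\kappa_1\ne0$ and an ideal $\nn$, both independent of $m$ and $\xi$, such that
\[
J_\xi(h_{\xi,\sigma})+\kappa_1\sum_{T_{11}=m}\beta_{\xi,\sigma}(T,\operatorname{Im}\tau_\sigma)\,q^T
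\]
is $\Gamma(\nn)$-invariant.
\end{lemma}
\begin{proof}
The sum over $y$ is Kudla's Green function $\mathfrak g$ for the Heegner divisor $Z$ of index $\Delta$. By Proposition 11.1 of \cite{Ku}, the current $dd^c\mathfrak g+\delta_Z$ is the corresponding Fourier coefficient of the Kudla--Millson theta series of $(B_\sigma^0,mQ)$, which has weight $3/2$. We evaluate this identity on $h_{\xi,\sigma}$ and use $dd^ch_{\xi,\sigma}=\iota_\xi^*\alpha_\sigma$. The resulting constant $\kappa_1$ only depends on normalizations at the infinite places. We then conclude as in Lemma \ref{lem:GKZ}.
\end{proof}

\section{Convergence of the generating series}\label{sec:conv}

The form $k$ was obtained by linear algebra, so a priori nothing is known about its size. We adapt the argument of \cite{Po}, beginning with a Sturm bound which is uniform in the representation.

\begin{lemma}\label{lem:sturm}
For each $\nn$ there is a constant $C$ with the following property. Let $f(\tau)=\sum_{D\gg0}a(D)e^{2\pi i\Tr(D\tau)}$ be a vector of holomorphic Hilbert modular forms of weight $3/2$, which transforms under $\Gamma(\nn)$ by unitary matrices. Then, in the Euclidean norm,
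\[
|a(D)|\le C(1+\Nm(D))^{3/2}\sum_{\Tr D'\le C}|a(D')|.
\]
\end{lemma}
\begin{proof}
Write $y:=\operatorname{Im}\tau$. By Koecher's principle, the expansion of $f$ at each cusp only has totally non-negative exponents. Its coefficients are eigenvectors of the unitary matrices attached to the translations. Thus the norm of any subseries is periodic under a lattice depending only on $\nn$ and the cusp, and Parseval's identity holds for its mean square over a period. This mean square decreases with each component of $y$. By subharmonicity, its value at a fixed height $y_0$ bounds the square of the subseries pointwise for $y\geq2y_0$, up to a constant.

Consequently there is a compact set $\Omega$, depending only on $\nn$, such that the expansions of $f$ at the cusps are $\ll\mu:=\sup_\Omega|f|$ on Siegel sets which cover a fundamental domain. Since $\Nm(y)^{3/4}|f(\tau)|$ is invariant, we get $|f(\tau)|\ll\mu(1+\Nm(y)^{-3/2})$ for all $\tau$. Taking $y=1/D$ gives $|a(D)|\ll\mu(1+\Nm(D))^{3/2}$.

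Applying Parseval's identity at a fixed height below $\Omega$, we also find that the subseries with $\Tr D>C$ is $\ll\mu e^{-\varepsilon C}$ on $\Omega$, with $\varepsilon>0$ fixed. For large $C$ it is at most $\mu/2$, and then $\mu\le2\sum_{\Tr D'\le C}|a(D')|$.
\end{proof}

\begin{proposition}\label{prop:growth}
We have $c(T,\varphi)\ll\|T\|^{O(1)}$.
\end{proposition}
\begin{proof}
The coefficients are supported on a lattice. The total mass of $Z(T,|\varphi|)$ is $\ll\|T\|^{O(1)}$. Indeed, as $[H]$ is compact, it is bounded by a constant times the number of $x\in V^2$ in finitely many lattices with $\|x\|\ll\|T\|^{1/2}$. By \eqref{eq:FJ} and Lemma \ref{lem:pot}, we thus have
\begin{equation}\label{eq:cj}
c(T,\varphi)=j(T,\varphi)+O\big(\|T\|^{O(1)}\big),
\end{equation}
where the $j(T,\varphi)$ are the coefficients of $\sum_\xi\vol(\xi)J_\xi(\ell_\xi)$.

By Lemma \ref{lem:GKZ}, this series is a Jacobi form of index $m$ for $\Gamma(\nn)$. After shrinking $\nn$ independently of $m$, its coefficients only depend on $D:=m\Delta$ and on $r$ modulo $\nn$. We decompose it with respect to the theta functions of the lattice $(\nn,mr^2)$, which transform by unitary matrices. Lemma \ref{lem:sturm} then gives
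\begin{equation}\label{eq:jbound}
|j(T,\varphi)|\ll(1+\Nm(D))^{3/2}\sum_{T'}|j(T',\varphi)|,
\end{equation}
where $T'$ has the same $m$, a bounded $r'$, and $\Tr D'\le C$.

Let $c^*(R)$ be the supremum of $|c(T,\varphi)|$ over $\Nm(\det T)\le R$. By \eqref{eq:sym}, the function $c(\cdot,\varphi)$ is invariant under a subgroup $\Gamma_1\subset\GL_2(\OO)$ of finite index. Hence $c^*(R)$ is finite. Reduction theory provides a finite set of $\delta\in\GL_2(F)$ such that every $T\gg0$ has a transform $T[\gamma\delta]$, with $\gamma\in\Gamma_1$, in a fixed Siegel set. On this set $r$ is bounded, the conjugates of $m$ are comparable to each other, the same holds for $D$, and $\Nm(m)\ll\Nm(D)$.

If $\Nm(\det T)\le R$, then this transform has size $R^{O(1)}$ and satisfies $\Nm(m)\ll R^{1/2}$. We apply \eqref{eq:cj} and \eqref{eq:jbound} to it, with $\varphi_\delta$ in place of $\varphi$. There are $R^{O(1)}$ matrices $T'$, each of size $R^{O(1)}$, and they satisfy $\Nm(\det T')=\Nm(mD')\ll R^{1/2}$. Using \eqref{eq:sym} once more, we obtain
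\[
1+c^*(R)\le R^{a}\big(1+c^*(R^{2/3})\big)
\]
for some $a$ and all large $R$. Iterating this yields $c^*(R)\ll R^{3a}$.
\end{proof}

\section{Theta lifts}\label{sec:theta}

In this section $\sigma$ is fixed and $\alpha_\sigma\in\mathcal A_\sigma(U)$ is arbitrary.

\subsection{A harmonic $(0,1)$-form}
A pair of vectors in $V\otimes_\sigma\R$ has coordinates $p=(p_1,p_2)$ and $n=(n_1,n_2)$. For a function $\Psi$ of these, let
\[
I_T(\Psi):=\int_{[H]}\Phi(h)\sum_{x\in V^2,\ Q(x)=T}\varphi(h_f^{-1}x)\Psi(h_\sigma^{-1}x)\,dh.
\]
Write $Y:=\operatorname{Im}\mathcal Z_\sigma$, $Y[p]:=pYp^t$, and $Y\{n\}:=nY\overline n^t$. We define one-forms in the variable $Y$ by
\[
\eta:=\big(Y[p]\,d\log\det Y-dY[p]\big)e^{-4\pi Y\{n\}},\qquad\omega_T:=I_T(\eta).
\]
Taking their $(0,1)$-parts in $\mathcal Z_\sigma$, we set $\omega_\sigma:=\sum_T\omega_T^{0,1}q^T$.

\begin{lemma}\label{lem:omega}
The form $\omega_\sigma$ is a cusp form of weight two for a congruence subgroup of $\Sp_4(\OO)$, and $\overline\partial^*\omega_\sigma=0$. Each $\omega_T$ is closed.
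\end{lemma}
\begin{proof}
For $a\in\GL_2(\R)$, replacing $x$ by $xa$ in $\eta$ has the same effect as replacing $Y$ by $aYa^t$. At $Y=1$ we have
\[
\eta=\big(p_2^2\,dY_{11}-2p_1p_2\,dY_{12}+p_1^2\,dY_{22}\big)\mathcal E,\qquad\mathcal E:=e^{-4\pi(|n_1|^2+|n_2|^2)}.
\]
Hence the components of $\omega_\sigma$ are theta lifts of $\Phi$. The Schwartz function is $p_ip_j$ times the Gaussian at $\sigma$, and it is the Gaussian at the other real places. In the Fock model, $\mathrm U(2)$ acts on $p$ and $\overline p$ by the standard representation, and on $n$ and $\overline n$ by its dual. The $p_ip_j$ span the type $(2,0)$, which is that of a $(0,1)$-form of weight two. This gives modularity.

The Fourier coefficients of the lift of $\Phi$ to $\SL_2$ unfold to inner products between $\pi_1$ and $\pi_2$, and so they vanish. By the tower property, $\omega_\sigma$ is cuspidal.

The function $\overline\partial^*\omega_\sigma$ is the lift attached to a Fock polynomial of degree at most four. It has $\mathrm U(2)$-type $\det^2$ and the same $\SO(2)\times\SO(2)$-weight as $p_1^2$. The $\mathrm U(2)$-type and the degree force it to be a multiple of $(p_1\overline p_2-\overline p_1p_2)^2$, which has weight zero. Hence it vanishes.

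Finally, consider the root vectors
\[
D_1:=\sum_j\big(n_j\partial_{\overline p_j}+p_j\partial_{\overline n_j}\big),\qquad D_2:=\sum_j\big(\overline n_j\partial_{\overline p_j}+p_j\partial_{n_j}\big)
\]
in the complexified Lie algebra of $H$ at $\sigma$. They annihilate $\Phi$, because $\alpha_\sigma$ is holomorphic in the first variable and antiholomorphic in the second. Thus $I_T(D_j\Psi)=0$. With $\Psi_{ij}:=D_1(p_i\overline n_j\mathcal E)+D_2(p_in_j\mathcal E)$, direct differentiation at $Y=1$ gives
\[
d\eta=\tfrac12(\Psi_{11}-\Psi_{22})\,dY_{11}\wedge dY_{22}+\Psi_{12}\,dY_{12}\wedge dY_{22}+\Psi_{21}\,dY_{12}\wedge dY_{11}.
\]
Since the $D_j$ commute with $\GL_2(\R)$, we get $d\omega_T=0$ everywhere.
\end{proof}

\subsection{Non-vanishing}
The restriction to admissible functions does not destroy the lift.

\begin{proposition}\label{prop:nonzero}
One can choose $S$, $U$, $\alpha_\sigma\in\mathcal A_\sigma(U)$, and an admissible $\varphi$ such that $\omega_\sigma\ne0$.
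\end{proposition}
\begin{proof}
Take an automorphic representation of $\mathrm{GO}(V)$ lying above the Jacquet--Langlands transfer of $\pi_1\boxtimes\pi_2$ (see Section 1 of \cite{HST}). Restrict its functions to $\mathrm O(V)(\A)$, and let $\Sigma$ be an irreducible summand. Conjugating by a rational similitude if necessary, we may assume that $\Sigma_\sigma$ contains a vector $\Phi_\sigma$ of weight $(2,-2)$. Let $S$ contain at least two places, the places above $2$, and all places at which $F$, $\B$, $\Sigma$, or some $\pi_j$ is ramified.

As $\pi_2$ is not a twist of $\pi_1$, their adjoint lifts differ at infinitely many places (Theorem 4.1.2 of \cite{Ram}). At such a place $v_0\notin S$, the Satake parameter is not fixed by the outer automorphism of $\SO_4$. Thus $\Sigma_{v_0}\otimes\det\cong\Sigma_{v_0}$. A product of an even number of local determinant characters is automorphic. Using $v_0$ to correct the parity, we may therefore twist $\Sigma$ by $\det$ at any chosen places in $S\cup\infty$.

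The lift of $\Sigma$ to $\Sp_4$ is cuspidal, and $\Sigma$ is tempered \cite{Bl}. Take factorizable data which are spherical outside $S\cup\infty$. By the Rallis inner product formula (Theorem 1.3 of \cite{GQT}), the square of the norm of the lift is a non-zero multiple of
\begin{equation}\label{eq:rallis}
L^S(1,\pi_1\times\pi_2)\prod_{w\in S\cup\infty}\int_{\mathrm O(V_w)}(h\varphi_w,\varphi_w)(h\Phi_w,\Phi_w)\,dh.
\end{equation}
The integrals converge absolutely. The $L$-value lies on the edge of the critical strip, and it is finite and non-zero. The sum of the local integrals for $\Sigma_w$ and $\Sigma_w\otimes\det$ is twice the integral $I_w$ over $\SO(V_w)$. So it suffices to make each $I_w$ non-zero.

At the definite places we use the Gaussian. At $\sigma$ we use $p_1^2$ times the Gaussian. Only the identity component of $\SO(2,2)$ contributes, and the integrand is bi-invariant under $\SO(2)\times\SO(2)$. Let $h$ be the product of hyperbolic rotations by $s_1$ and $s_2$ in the planes $(\operatorname{Re}p,\operatorname{Re}n)$ and $(\operatorname{Im}p,\operatorname{Im}n)$. The matrix coefficient of $\Phi_\sigma$ at $h$ is positive. By a Gaussian integral, that of $\varphi_\sigma$ is a positive multiple of
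\[
(\cosh s_1\cosh s_2)^{-2}\left(\frac1{\cosh s_1}+\frac1{\cosh s_2}\right)^2.
\]
Hence $I_\sigma>0$ by the Cartan decomposition.

Let $v\in S$. The tensor product of the two local representations of $G_v$ has a non-zero vector fixed by $K_0^\times$, for some quadratic field $K_0\subset\B_v$. If $\B_v$ is split, this holds because each factor contains all but finitely many characters of $K_0^\times/F_v^\times$. Otherwise it holds because every irreducible representation of $G_v$ has a vector fixed by some maximal torus \cite{Wa}. The diagonal torus $K_0^\times/F_v^\times$ is the pointwise stabilizer of the anisotropic plane $K_0\subset V_v$. Since similitudes permute the constituents of the restriction to $\SO(V_v)$ transitively, we find a non-zero $\Phi_v\in\Sigma_v$ which is fixed by the stabilizer in $\SO(V_v)$ of a pair $x_0$ with $Q(x_0)$ anisotropic.

Let $\varphi_v$ be the characteristic function of a small compact open neighborhood of $x_0$. For $T$ near $Q(x_0)$, choose $x_T=x_0a_T$ with $Q(x_T)=T$ and $a_T\in\GL_2(F_v)$ near $1$. Integrating first over the fibers of $Q$, we get
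\[
I_v=\int\Big\|\int_{\SO(V_v)}\varphi_v(h^{-1}x_T)\,h\Phi_v\,dh\Big\|^2dT
\]
for a positive measure $dT$. We have $h\Phi_v=\Phi_v$ on the support of the inner integrand, so $I_v>0$.

Thus \eqref{eq:rallis} is non-zero. The integral over $[\mathrm O(V)]$ is an average of integrals over $[H]$, in which the data are translated by local reflections. At $\sigma$ we may use the reflection $n\mapsto\overline n$, and outside $S$ we may use reflections which fix the data. These translations preserve the weight, the archimedean Schwartz functions, and the support condition. One of the integrals over $[H]$ is therefore non-zero, and by strong approximation it gives $\omega_\sigma\ne0$.

By averaging, the corresponding $\alpha_\sigma$ can be taken invariant under $H(\OO_v)$ for $v\notin S$. It is then spherical at these places, since the $\SL_2(\OO_v)$-invariants of an unramified representation form a line. It only remains to take $U_v$ small enough for $v\in S$.
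\end{proof}

\subsection{A non-holomorphic Eichler integral}
For admissible $\varphi$, define
\[
g_T(Y):=-\int_1^\infty I_T\big(Y[p]e^{-4\pi tY\{n\}}\big)dt,\qquad\mathcal G_\sigma:=\sum_Tg_T(Y)q^T.
\]
This is a variant of the Green forms of Garcia and Sankaran \cite{GS}, paired with $\alpha_\sigma$. We say that a function has \emph{moderate growth} if it is bounded by a polynomial in $\|\operatorname{Im}\mathcal Z\|+\|(\operatorname{Im}\mathcal Z)^{-1}\|$.

\begin{lemma}\label{lem:eichler}
The function $\mathcal G_\sigma$ has moderate growth, and $\overline\partial\mathcal G_\sigma=\omega_\sigma$. There is a constant $\kappa_2\neq0$ such that
\[
\lim_{Y_{11}\to\infty}g_T(Y)=\begin{cases}\kappa_2\sum_\xi\vol(\xi)\beta_{\xi,\sigma}(T,Y_{22})&\text{if }m\gg0,\\0&\text{otherwise.}\end{cases}
\]
This limit may be taken termwise in each Fourier--Jacobi coefficient of $\mathcal G_\sigma$.
\end{lemma}
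\begin{proof}
Since $[H]$ is compact, we may let $h_\sigma$ range over a compact set $\Omega$ and $x$ over finitely many lattices. By admissibility, the numbers $Q(x_1)$, $Q(x_2)$, and $\det Q(x)$ are non-zero. They lie in a fixed fractional ideal, so their absolute values at $\sigma$ are $\gg\|x\|^{-O(1)}$.

Up to a factor bounded above and below, $n_j(h_\sigma^{-1}x)$ is a polynomial of bidegree $(1,1)$ in the two upper half-plane variables. If $|n_j|$ is less than a suitable negative power of $\|x\|$, then its gradient has size comparable to $|p_j|$, and thus to $|\sigma Q(x_j)|^{1/2}$. If both $|n_j|$ are this small, then the Jacobian of $(n_1,n_2)$ has size comparable to $|\operatorname{Im}(p_1\overline p_2)|$, and thus to $|\sigma\det Q(x)|^{1/2}$. By a change of variables, the part of $\Omega$ with $|n_j|\le\delta_j$ for $j=1,2$ has volume $\ll\|x\|^{O(1)}\delta_1^2\delta_2^2$. Hence for $a,b>0$ we have
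\begin{equation}\label{eq:trans}
\int_\Omega e^{-a|n_1|^2-b|n_2|^2}dh_\sigma\ll\frac{\|x\|^{O(1)}}{ab}.
\end{equation}

The product $|q^{Q(x)}|e^{-4\pi Y\{n\}}$ is a Gaussian in $x$, and by \eqref{eq:trans} the integrand defining $g_T$ is $O(t^{-2})$. This proves absolute convergence and moderate growth. Let $\rho_t$ be the map $Y\mapsto tY$. As $\omega_T$ is closed, Cartan's formula gives
\[
\frac{d}{dt}\rho_t^*\omega_T=d\,I_T\big(Y[p]e^{-4\pi tY\{n\}}\big).
\]
By \eqref{eq:trans} we have $\rho_t^*\omega_T=O(1/t)$. Therefore $dg_T=\omega_T$, and so $\overline\partial\mathcal G_\sigma=\omega_\sigma$.

We turn to the limit. We have $Y[p]\ll Y_{11}\|x\|^2$. Reserving a fixed part of the exponent for the Gaussian decay in $x$, we apply \eqref{eq:trans} with $a\asymp tY_{11}$ and $b\asymp t$. The resulting bound is uniform in $Y_{11}$, so the limit commutes with the sum over $x$ and the integral over $t$. The integral over $h_\sigma$ concentrates on the locus $n_1=0$, which is empty if $\sigma(m)<0$. The other conjugates of $m$ are always positive.

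For $m\gg0$, we unfold the sum over $x_1$. Modulo rotations, the locus $n_1=0$ then consists of the points $(g,g\xi)$, with the weights $\vol(\xi)$ from \eqref{eq:fubini}. On it we have $p_1^2=\sigma(m)$ and $|n_2|^2=\sigma(m)|n(g_\sigma^{-1}yg_\sigma)|^2$. The transversal measure is a fixed multiple of $d^2n_1/\sigma(m)$. With $s:=Y_{22}|n_2|^2$, completing the square in $n_1$ shows that the transversal integral tends to a fixed multiple of
\[
\int_1^\infty\int_\C Y_{11}e^{-4\pi t(Y_{11}|n_1|^2+s)}d^2n_1\,dt=\tfrac14\mathrm E(4\pi s).
\]
This is the kernel of $\beta_{\xi,\sigma}$, and the constant does not depend on $m$.
\end{proof}

\section{Proofs of Theorems \ref{thm:ell}, \ref{thm:RM}, and \ref{thm:main} and of Corollary \ref{cor:Q}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Integrality is preserved by correspondences. Hence, as $U$ varies, the $\alpha$ which satisfy the hypothesis form a $G\times G$-stable space. This space is also stable under complex conjugation followed by the interchange of the two factors. The limit of the $\mathcal A_\sigma(U)$ is the sum of two non-isomorphic irreducible representations, which are swapped by this operation. So if the theorem fails, then for some $\sigma_0$ every element of every $\mathcal A_{\sigma_0}(U)$ is the $\sigma_0$-component of such an $\alpha$. By averaging, $\alpha$ may be taken of level $U$. By Proposition \ref{prop:nonzero}, we may then assume that $\omega_{\sigma_0}\ne0$ for some admissible $\varphi$.

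For each $\sigma$ let $\kappa_\sigma:=\kappa_1/\kappa_2$, with the constants from Lemmas \ref{lem:infinite} and \ref{lem:eichler}. Define
\[
\mathcal F:=\sum_{T\gg0}c(T,\varphi)q^T+\sum_\sigma\kappa_\sigma\mathcal G_\sigma.
\]
By Proposition \ref{prop:growth} and Lemma \ref{lem:eichler}, this is a smooth function of moderate growth, and
\begin{equation}\label{eq:dbar}
\overline\partial\mathcal F=\sum_\sigma\kappa_\sigma\omega_\sigma.
\end{equation}
It is invariant under a lattice of translations. By \eqref{eq:sym} and the definition of $g_T$, it is also invariant under $\mathcal Z\mapsto a\mathcal Za^t$ for $a$ in a congruence subgroup of $\SL_2(\OO)$.

Choose $\nn$ such that Lemma \ref{lem:GKZ}, Proposition \ref{prop:finite}, and Lemma \ref{lem:infinite} apply, and such that all $\omega_\sigma$ are $\Gamma(\nn)$-invariant. For $\gamma\in\Gamma(\nn)$, the function $\mathcal F|\gamma-\mathcal F$ is holomorphic by \eqref{eq:dbar}. It is periodic in $\tau'$, so the coefficient of $e^{2\pi i\Tr(m\tau')}$ is independent of $\operatorname{Im}\tau'$. We may thus compute this coefficient by letting $\operatorname{Im}\tau'\to\infty$. The limit commutes with $\gamma$, which merely translates $\tau'$ by a function of $(\tau,z)$.

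By Lemma \ref{lem:eichler}, the limit vanishes unless $m\gg0$. For $m\gg0$, the same lemma and \eqref{eq:FJ} show that the $m$-th Fourier--Jacobi term of $\mathcal F$ gets replaced by
\[
\sum_\xi\vol(\xi)\bigg(J_\xi(\ell_\xi)+\sum_{v\in S}J_\xi(h_{\xi,v})+\sum_\sigma\Big(J_\xi(h_{\xi,\sigma})+\kappa_1\sum_{T_{11}=m}\beta_{\xi,\sigma}(T,\operatorname{Im}\tau_\sigma)q^T\Big)\bigg).
\]
Each of the three parts is $\gamma$-invariant by our choice of $\nn$. Hence $\mathcal F|\gamma=\mathcal F$.

Conjugating $\Gamma(\nn)$ by the matrices $a$ above, we see that the stabilizer of $\mathcal F$ in $\Sp_4(\OO)$ contains a subgroup of finite index in every root group. Such root subgroups generate a subgroup of finite index in $\Sp_4(\OO)$ \cite{Ti}. We may therefore take Petersson inner products on an arithmetic quotient. Since $\mathcal F$ has moderate growth and $\omega_{\sigma_0}$ is cuspidal, Stokes' theorem and Lemma \ref{lem:omega} give
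\[
\kappa_{\sigma_0}(\omega_{\sigma_0},\omega_{\sigma_0})=(\overline\partial\mathcal F,\omega_{\sigma_0})=(\mathcal F,\overline\partial^*\omega_{\sigma_0})=0.
\]
This contradicts $\omega_{\sigma_0}\neq0$.
\end{proof}

At a real place, complex conjugation interchanges the K\"unneth components $H^{1,0}\otimes H^{0,1}$ and $H^{0,1}\otimes H^{1,0}$. Hence $\bigoplus_\sigma\mathcal A_\sigma(U)$ is the complexified dual of the corresponding part of the Deligne cohomology. Theorem \ref{thm:main} thus says that the regulator is surjective on the integral classes of the $(\pi_1,\pi_2)$-part of $h^1(M_U)\otimes h^1(M_U)$.

\begin{proof}[Proof of Theorem \ref{thm:ell}]
The motives $h^2(E_1)$ and $h^2(E_2)$ are covered by Dirichlet's theorem, so we only need to treat $h^1(E_1)\otimes h^1(E_2)$. Surjectivity for this motive descends along finite extensions, by taking norms.

In case (b), we may thus enlarge $F$ so that $F\ne\Q$ and both curves are modular (Theorem 5.4.1 of \cite{BLGGT}). In case (a), if $F=\Q$, we replace $F$ by a cyclic cubic field. We take $\B$ split if $[F:\Q]$ is odd. Otherwise we let it ramify at one prime as in (b), where both representations are twists of the Steinberg representation.

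By the theorems of Jacquet--Langlands and Faltings, $E_1$ and every quadratic twist $E_2^\chi$ of $E_2$ are isogeny factors of the Jacobian of some $M_U$. The associated representations are not twists of each other, since the curves are not geometrically isogenous. The restriction of scalars of our motive from $L$ to $F$ is the sum of the $h^1(E_1)\otimes h^1(E_2^\chi)$ over the characters $\chi$ of $\mathrm{Gal}(L/F)$. Theorem \ref{thm:main} applies to each summand.

Finally, the target of \eqref{eq:reg} has dimension $3r_1+4r_2$, and $\mathrm{NS}(X)$ has rank two.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Q}]
Apply Theorem \ref{thm:ell} (b) over the maximal totally real subfield.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RM}]
After extending coefficients, $h^1(A)$ is a sum of motives $h_\lambda$ of rank two, indexed by the embeddings of $\mathrm{End}_F(A)_\Q$. Then $h^2(A)$ is the sum of their determinants and of the $h_\lambda\otimes h_{\lambda'}$, over unordered pairs with $\lambda\ne\lambda'$. The determinants are spanned by divisor classes over $F$, so Dirichlet's theorem applies to them.

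For the remaining summands we enlarge $F$ and choose $\B$ as in the proof of Theorem \ref{thm:ell}. The $h_\lambda$ then belong to representations $\pi_\lambda$ with trivial central character. If two of these were twists of each other, then Faltings' theorem would show that $\mathrm{End}_{\overline F}(A)$ is not commutative. Hence Theorem \ref{thm:main} applies.
\end{proof}

\section{Future questions}\label{sec:future}

We end with three problems which the argument leaves open.
\begin{enumerate}[leftmargin=*]
\item The value $L(1,\pi_1\times\pi_2)$ enters through \eqref{eq:rallis}, but we only use that it is non-zero. Beilinson's conjecture predicts that it is a period times a $d\times d$ determinant of regulators. Proving this seems to require a comparison between the rational structures of the coherent cohomology of Hilbert--Siegel varieties in degrees $1$ and $d$.
\item If $\pi_2$ is a twist of $\pi_1$, then chains on Hecke curves can have non-zero boundary at infinitely many good primes, and Lemma \ref{lem:kv} has to be modified. This case is needed for $E\times E$ over CM fields.
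\item If $d$ is even and there is no finite place at which $\pi_1$ and $\pi_2$ are both square-integrable, then they do not occur on a common Shimura curve. We do not know where to find the cycles in this situation.
\end{enumerate}

\end{document}
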